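\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\mm}{/\!\!/}

\begin{document}
\title{The Exponential Growth of Mod $p$ Loop Space Homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a simply connected finite complex and let $p$ be any prime. Then
either $H_{\ast}(\Omega X;\mathbb{F}_{p})$ grows at most polynomially or its
primitive subspace grows exponentially. This was conjectured by F\'{e}lix,
Halperin and Thomas in 1993. We prove the same alternative for every
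connected cocommutative Hopf algebra of finite type and finite depth, and
hence for simply connected spaces with finitely generated cohomology algebra.
\end{abstract}

\maketitle

\section{Introduction}

In his thesis of 1951, J.-P. Serre \cite{Serre} showed that the loop space of
a simply connected finite complex $X$ has non-zero homology in infinitely
many degrees, over any field for which $X$ is not acyclic. How fast this
homology grows is well understood over $\mathbb{Q}$: either it grows
polynomially or its primitives grow exponentially \cite{FHT82}, and in the
latter case there is an asymptotic formula \cite{FHT09}. A parallel
alternative holds for local rings \cite{Avramov}. Over $\mathbb{F}_{p}$,
J. McCleary \cite{McCleary} proved that the Betti numbers of $\Omega X$ are
unbounded when the cohomology of $X$ needs at least two generators.
Y. F\'{e}lix, S. Halperin and J.-C. Thomas \cite{FHT91}, \cite{FHT93} then
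proved that $\sum_{i\leq N}\dim H_{i}(\Omega X;\mathbb{F}_{p})$ is either
bounded by a polynomial in $N$ or eventually exceeds $B^{\sqrt{N}}$ for some
$B>1$. In the second case the primitives were known to grow exponentially
when $p$ is large relative to $\dim X$, and it was conjectured in
\cite{FHT93} that they do so for every $p$.

This paper proves that conjecture. Our main result (Theorem \ref{main}) says
that over any field $\Bbbk$, if $H=H_{\ast}(\Omega X;\Bbbk)$ does not have
polynomial growth, then its primitive subspace $P$ satisfies
\begin{equation*}
\sum_{i\leq N}\dim P_{i}\geq B^{N}\quad\text{for some }B>1\text{ and all large }N,
\end{equation*}
and $\frac{1}{N}\log\sum_{i\leq N}\dim H_{i}$ has a limit. In place of
finiteness, it is enough that the algebra $H^{\ast}(X;\Bbbk)$ be finitely
generated, or that $X$ have finite type and finite category. Thus the result
covers $p$-completed classifying spaces of finite groups, for which R. Levi
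\cite{Levi} obtained the bound $B^{\sqrt{N}}$. To our knowledge,
$B^{\sqrt{N}}$ has remained the best lower bound valid at all primes. When $H$
happens to be the enveloping algebra of a Lie algebra, that Lie algebra was
shown in \cite{FHT03} to grow faster than any polynomial.

The rational proof passes to the connected covers of $X$, whose rational
category is bounded by that of $X$. Mod $p$ this fails at once, since the
$3$-connected cover of $S^{3}$ has infinite cup length. We work instead with $H$.
Like an $A_{\infty}$-bialgebra of S. Saneblidze and R. Umble \cite{SU},
it carries at the same time a coproduct and the
higher products that remember $X$, and the compatibility of the two
structures propagates operations across tensor products. We play one
structure against the other. Compatibility at the chain level, together with
the higher products, produces a non-zero class $z\in\Tor^{H}(\Bbbk,H^{\vee})$.
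Compatibility in homology produces a normal series of $H$ with commutative
subquotients, which replaces the tower of connected covers. Since a strict
chain model is available, we need neither the explicit mixed operations of
\cite{SU} nor diagonals on permutahedra, and no result of \cite{SU} is assumed.

Suppose that $H$ has $u$ independent primitives in degrees between $n/2$ and
$n$. They generate a commutative subquotient with about $u^{k}/k!$ monomials
of length $k$. If $H$ had too few primitives in degrees up to $kn$, some
combination of these monomials would act null-homotopically on an initial
part of a resolution. An $(m+1)\times(m+1)$ array of such homotopies, where
$m$ is the homological degree of $z$, would exhibit $z$ as a boundary. By
letting each homotopy have much larger degree than its predecessor, we obtain
an estimate whose losses are summable under iteration. Section 2 contains the
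normal series and the class $z$, Section 3 the homotopies, and Section 4 the
growth theorems.

\section{Hopf Algebras of Finite Depth}

Let $\Bbbk$ be a field of characteristic $p\geq0$. Extension of scalars
changes none of the dimensions we consider, so we assume that $\Bbbk$ is
perfect. Commutativity is understood in the graded sense, $\bar{A}$ is the
augmentation ideal of $A$, and $\Pi_{V}(t)$ is the Poincar\'{e} series of $V$.
For real $x$, the symbols $V_{\leq x}$ and $V_{\geq x}$ denote the parts of
$V$ in the indicated degrees. Given a positively graded space $W$, let $S(W)$
be the free commutative algebra on $W$, divided by all $p^{th}$ powers of
elements of positive degree when $p>0$. It is a Hopf algebra whose primitive
subspace is $W$.

Unless stated otherwise, $H$ is a connected cocommutative Hopf algebra of
finite type with primitive subspace $P$. Set
\begin{equation*}
g(x)=\dim P_{\leq x}\text{ \ \ and \ \ }\rho(x)=g(x)-g(x/2).
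\end{equation*}
The graded dual $H^{\vee}$ lies in degrees $\leq0$. It is a commutative Hopf
algebra, and a left $H$-module via $(h\varphi)(x)=\pm\varphi(xh)$.

We use three classical facts from \cite{MM}. First, a connected Hopf algebra
is free as a left and as a right module over any sub Hopf algebra. Second
(Borel), a connected commutative Hopf algebra of finite type is, as an
algebra, a tensor product of monogenic algebras. These are exterior on a
generator of odd degree when $p\neq2$, and otherwise polynomial or truncated
at a power of $p$. Third, a primitively generated Hopf algebra with
primitives $L$ has a Poincar\'{e}-Birkhoff-Witt filtration with associated
graded algebra $S(L)$. We also use the spectral sequence
\begin{equation}
E_{i,j}^{2}=\Tor_{i}^{H\mm J}\left(\Bbbk,\Tor_{j}^{J}(\Bbbk,M)\right)
\Longrightarrow\Tor_{i+j}^{H}(\Bbbk,M)  \label{HS}
\end{equation}
of a normal sub Hopf algebra $J\subset H$ \cite[XVI.6]{CE}. It preserves
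internal degree and is natural in the left $H$-module $M$.

\subsection{A normal series}

Choose a minimal set of homogeneous algebra generators
$\varphi_{1},\varphi_{2},\ldots$ of $H^{\vee}$, of degrees
$-d_{1},-d_{2},\ldots$ with $d_{1}\leq d_{2}\leq\cdots$. Since $P$ is dual to
the indecomposables of $H^{\vee}$, exactly $g(x)$ of the $d_{i}$ are at most
$x$. Let $O_{s}$ be the subalgebra generated by
$\varphi_{1},\ldots,\varphi_{s}$. For degree reasons the reduced coproduct of
$\varphi_{i}$ lies in $O_{i-1}\otimes O_{i-1}$, so $O_{s}$ is a sub Hopf
algebra. Define
\begin{equation*}
K_{s}=\left(H^{\vee}\mm O_{s}\right)^{\vee},\text{ \ so that \ }
H=K_{0}\supset K_{1}\supset K_{2}\supset\cdots.
\end{equation*}

\begin{lemma}
\label{series}Let $s<t$.

\begin{enumerate}
\item[\textit{(i)}] $K_{s}$ is normal in $H$ and $(H\mm K_{s})^{\vee}=O_{s}$.
The primitives of $K_{s}$ have a basis in the degrees $d_{i}$, $i>s$.

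\item[\textit{(ii)}] $K_{s}\mm K_{t}$ is a sub Hopf algebra of $H\mm K_{t}$
whose primitives have a basis in the degrees $d_{s+1},\ldots,d_{t}$.

\item[\textit{(iii)}] If $d_{t}<2d_{s+1}$, then $K_{s}\mm K_{t}$ is
commutative, and any graded subspace $W$ of its primitives generates a copy
of $S(W)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The surjection $H\rightarrow O_{s}^{\vee}$ kills $\bar{K}_{s}$. By freeness,
$H/H\bar{K}_{s}$, $H/\bar{K}_{s}H$ and $O_{s}^{\vee}$ all have Poincar\'{e}
series $\Pi_{H}/\Pi_{K_{s}}$. Hence $H\bar{K}_{s}=\bar{K}_{s}H$ is the
kernel. The images of the $\varphi_{i}$ with $i>s$ minimally generate
$K_{s}^{\vee}$, and (i) follows.

Applying (i) to $K_{s}$, we see that $(K_{s}\mm K_{t})^{\vee}$ is the
subalgebra of $K_{s}^{\vee}$ minimally generated by
$\varphi_{s+1},\ldots,\varphi_{t}$. The map
$K_{s}\mm K_{t}\rightarrow H\mm K_{t}$ is injective because $H$ is free over
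$K_{s}$. This gives (ii).

If $d_{t}<2d_{s+1}$, these generators are primitive in $K_{s}^{\vee}$ for
degree reasons. So $K_{s}\mm K_{t}$ embeds in the dual of a free commutative
algebra on primitive generators. This dual is a divided power algebra; it is
commutative, and its $p^{th}$ powers vanish in positive degrees when $p>0$.
Hence the inclusion of $W$ extends to a map of Hopf algebras
$S(W)\rightarrow K_{s}\mm K_{t}$, which is injective because it is injective
on primitives.
\end{proof}

\subsection{Words}

A \emph{letter} is a pair $(i,f)$ with $f\geq0$, and its \emph{weight} is
$p^{f}d_{i}$. When $p=0$ we allow only the letters $(i,0)$, of weight $d_{i}$.
A \emph{word} is a finite sequence of letters, possibly empty, and its weight
is the sum of their weights. The next estimate uses the filtrations of
J. P. May \cite{May}.

\begin{lemma}
\label{words}The dimension of $\Tor_{j}^{K_{s}}(\Bbbk,\Bbbk)_{\leq N}$ is at
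most the number of words of length $j$ and weight $\leq N$ in the letters
$(i,f)$ with $i>s$.
\end{lemma}

\begin{proof}
Filter $K=K_{s}$ by powers of $\bar{K}$. The associated graded Hopf algebra
is primitively generated, so it has in turn a filtration with associated
graded algebra $S(L)$ for some $L$. Both filtrations are finite in each
degree. The induced filtrations of the bar construction show that
$\dim\Tor^{K}(\Bbbk,\Bbbk)\leq\dim\Tor^{S(L)}(\Bbbk,\Bbbk)$ in each bidegree.

For a monogenic algebra on a generator $x$, the space $\Tor_{j}$ has
dimension at most one and lies in internal degree $\geq j|x|$. By the
K\"{u}nneth formula, $\dim\Tor_{j}^{S(L)}(\Bbbk,\Bbbk)_{\leq N}$ is at most
the number of $j$-tuples of basis elements of $L$ of total degree $\leq N$.

Finally, Borel's theorem for $K^{\vee}$ gives $\Pi_{K}=\Pi_{S(L^{\prime})}$,
where $L^{\prime}$ has as a basis some of the letters $(i,f)$ with $i>s$,
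graded by weight. Since $\Pi_{S(L)}=\Pi_{K}$ determines $\Pi_{L}$, we have
$\Pi_{L}=\Pi_{L^{\prime}}$.
\end{proof}

\subsection{Depth and DG bialgebras}

\begin{definition}
A connected algebra $H$ of finite type has \underline{finite depth} if
$\Tor_{m}^{H}(\Bbbk,H^{\vee})\neq0$ for some $m$.
\end{definition}

\noindent The dual of this space is $\Ext_{H}^{m}(\Bbbk,H)$, so this is the
usual notion. The depth theorem of F\'{e}lix, Halperin, Lemaire and Thomas
\cite{FHLT} states that if $X$ is simply connected, each $H_{i}(X;\Bbbk)$ is
finite dimensional and $X$ has finite Lusternik-Schnirelmann category, then
$H_{\ast}(\Omega X;\Bbbk)$ has finite depth. We add a variant that uses the
coproduct at the chain level. The Koszul object in its proof is taken from
Dwyer, Greenlees and Iyengar \cite{DGI}.

\begin{proposition}
\label{depth}Let $A$ be a non-negatively graded augmented DGA whose homology
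$H$ is connected and of finite type. Suppose that

\begin{enumerate}
\item[\textit{(i)}] $\Tor^{A}(\Bbbk,\Bbbk)$ is finite dimensional, or

\item[\textit{(ii)}] $A$ is a DG bialgebra and $R=\Ext_{A}(\Bbbk,\Bbbk)$ is a
finitely generated algebra.
\end{enumerate}

\noindent Then $H$ has finite depth.
\end{proposition}

\begin{proof}
We first find a right DG module $C$ such that $H(C)$ is non-zero and both
$H(C)$ and $\Tor^{A}(C,\Bbbk)$ are finite dimensional. In case (i) take
$C=\Bbbk$.

In case (ii) the coproduct makes the derived category of right $A$-modules
monoidal with unit $\Bbbk$. By the interchange law, $R$ is commutative, and
for $x\in R$ the map that $C\otimes x:C\rightarrow\Sigma^{|x|}C$ induces on
$\Ext_{A}(C,\Bbbk)$ is multiplication by $x$ up to sign. Choose generators
$x_{1},\ldots,x_{q}$ of $R$ of positive degree. Let $C_{0}=\Bbbk$ and let
$C_{i}$ be the cone of $C_{i-1}\otimes x_{i}$. This map is zero in homology,
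so $\dim H(C_{i})=2^{i}$. The $R$-module $\Ext_{A}(C_{i},\Bbbk)$ is an
extension of shifts of the kernel and the cokernel of $x_{i}$ on
$\Ext_{A}(C_{i-1},\Bbbk)$. Since $R$ is noetherian, it follows inductively
that this module is finitely generated and killed by powers of
$x_{1},\ldots,x_{i}$. Thus $\Ext_{A}(C_{q},\Bbbk)$, which is the dual of
$\Tor^{A}(C_{q},\Bbbk)$, is finite dimensional. Take $C=C_{q}$.

The lowest homology of $C$ survives in $\Tor^{A}(C,\Bbbk)$. Let $d$ be the
highest degree in which the latter is non-zero. Suppose that a left DG module
$M$ has homology in degrees $\leq0$. Then $M$ is the union of its Postnikov
truncations, each a finite extension of sums of modules $\Sigma^{i}\Bbbk$
with $i\leq0$. Hence $\Tor^{A}(C,M)$ vanishes in degrees $>d$. Taking
$M=A^{\vee}/\Bbbk$, we find that $\Tor^{A}(C,\Bbbk)$ injects into
$\Tor^{A}(C,A^{\vee})$ in degree $d$.

Now filter the bar construction $B(C,A,A^{\vee})$ by length. This filtration
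is exhaustive and bounded below, so its spectral sequence converges; the
higher differentials record the $A_{\infty}$-operations inherited by the
homology. The abutment is non-zero, and therefore so is
$E^{2}=\Tor^{H}(H(C),H^{\vee})$. Since $H(C)$ is a finite extension of
trivial modules, $\Tor^{H}(\Bbbk,H^{\vee})\neq0$.
\end{proof}

\begin{example}
Let $H$ be the polynomial algebra on one primitive generator in each positive
even degree. Then $\dim H_{2N}$ is the number of partitions of $N$, whose
logarithm has order $\sqrt{N}$. So a Hopf algebra structure alone does not
exclude intermediate growth. Here the depth is infinite.
\end{example}

\section{Staircases of homotopies}

In this section we show that a large commutative algebra acting on a complex
with small homology turns cycles into boundaries. Fix an integer $m\geq0$.

\subsection{Staircases}

Let $E$ be a connected commutative algebra of finite type. Let $F=V\otimes E$
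be a complex of free right $E$-modules. Here $V=\bigoplus_{j\geq0}V_{j}$, each
$V_{j}$ has a non-negative internal grading of finite type, and $\partial$
lowers $j$ by one and preserves internal degree. Write $V_{j,\leq D}$ for the
part of $V_{j}$ in internal degrees $\leq D$. Then
\begin{equation*}
F\langle D\rangle=\bigoplus_{j\leq m}V_{j,\leq D}\otimes E
\end{equation*}
is a subcomplex of $F$. For homogeneous $f\in E$, define
$\lambda_{f}(x)=(-1)^{|f||x|}xf$, where $|x|$ is the internal degree. This is
a chain map of right $E$-modules.

Given a left $E$-module $M$, identify $F\otimes_{E}M$ with $V\otimes M$. Then
$\lambda_{f}$ induces $v\otimes\varphi\mapsto\pm v\otimes f\varphi$. The map
induced by any $E$-linear map of free modules is natural in $M$, so it
preserves the property of having coefficients in a given submodule of $M$.

Fix subalgebras $E_{0},\ldots,E_{m}\subset E$ and real numbers
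$D_{0}<D_{1}<\cdots<D_{m+1}$.

\begin{definition}
A \underline{staircase} is a family $(f_{j},h_{j})_{0\leq j\leq m}$ in which

\begin{enumerate}
\item[\textit{(i)}] $f_{j}\in E_{j}$ is non-zero and homogeneous, with
$0<|f_{j}|\leq D_{j+1}-D_{j}$;

\item[\textit{(ii)}] $h_{j}:F\langle D_{j}\rangle\rightarrow F$ is
$E$-linear, of homological degree $1$ and internal degree $|f_{j}|$, and
$\partial h_{j}+h_{j}\partial=\lambda_{f_{j}}$ on $F\langle D_{j}\rangle$.
\end{enumerate}
\end{definition}

\noindent Note that $h_{j}$ takes $V_{i,\leq D_{j}}$ into
$V_{i+1,\leq D_{j+1}}\otimes E$ for $i\leq m$.

\begin{proposition}
\label{exists}A staircase exists if for $0\leq j\leq m$,
\begin{equation*}
\dim(\bar{E}_{j})_{\leq D_{j+1}-D_{j}}>\Big(\sum_{i\leq m}\dim V_{i,\leq D_{j}}\Big)
\Big(\sum_{i\leq m}\dim H_{i}(F)_{\leq D_{j+1}}\Big).
\end{equation*}
\end{proposition}

\begin{proof}
Let $\mathcal{H}$ be the graded space of homotopy classes of $E$-linear chain
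maps $F\langle D_{j}\rangle\rightarrow F$ of homological degree $0$ and
internal degree $\leq D_{j+1}-D_{j}$. Filter $F\langle D_{j}\rangle$ by
homological degree. The subquotients are free modules with zero differential,
and a basis element of $V_{i,\leq D_{j}}$ contributes at most
$\dim H_{i}(F)_{\leq D_{j+1}}$ to $\dim\mathcal{H}$. So $\dim\mathcal{H}$ is
at most the right-hand side. The graded linear map
$f\mapsto\lbrack\lambda_{f}]$ from $(\bar{E}_{j})_{\leq D_{j+1}-D_{j}}$ to
$\mathcal{H}$ therefore has a non-zero homogeneous element in its kernel.
\end{proof}

\begin{theorem}
\label{stair}Suppose that a staircase exists. Let $M$ be a graded left
$E$-module with a decomposition
\begin{equation*}
M\approx Y\otimes E_{0}^{\vee}\otimes\cdots\otimes E_{m}^{\vee}
\end{equation*}
in which each $E_{j}$ acts through its own factor. Identify $Y$ with the
submodule annihilated by $\bar{E}_{0},\ldots,\bar{E}_{m}$. Then for $j\leq m$
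and any $N$, every cycle in $V_{j,\leq D_{0}}\otimes Y_{\geq-N}$ is a
boundary in $V\otimes M_{\geq-N-(D_{m+1}-D_{0})}$.
\end{theorem}

The model for this statement is Rees's theorem that $\Ext^{j}(Z,E)=0$ for
$j\leq m$ when a regular sequence of length $m+1$ annihilates $Z$. Families
of homotopies for the multiplications by such a sequence go back to
J. Shamash \cite{Shamash}. In our situation the $f_{j}$ may be nilpotent and
each homotopy is only partially defined. Placing the $f_{j}$ in separate
tensor factors takes the place of regularity.

\begin{proof}
Define $E$-submodules $L_{j}\supset L_{j}^{\prime}\supset L_{j}^{\prime\prime}\supset Y$ of $M$ by
\begin{align*}
L_{j}&=\{\varphi:f_{i}\varphi=0\text{ for }i>j\}, \\
L_{j}^{\prime}&=\{\varphi\in L_{j}:\bar{E}_{i}\varphi=0\text{ for }i<j\}, \\
L_{j}^{\prime\prime}&=\{\varphi\in L_{j}:\bar{E}_{i}\varphi=0\text{ for }i\leq j\}.
\end{align*}
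Then $L_{j}\cap\ker f_{j}=L_{j-1}$ and
$L_{j}^{\prime}\cap\ker f_{j}=L_{j-1}^{\prime\prime}$. Let $1\in E_{i}^{\vee}$
be the augmentation. In terms of the decomposition of $M$,
\begin{equation*}
L_{j}^{\prime\prime}=Y\otimes1\otimes\cdots\otimes1\otimes\ker f_{j+1}\otimes\cdots\otimes\ker f_{m}.
\end{equation*}
Since $f_{j}\neq0$, there is a homogeneous $\gamma\in E_{j}^{\vee}$ with
$f_{j}\gamma=1$. Substituting $\gamma$ for $1$ in the factor $E_{j}^{\vee}$
shows that $L_{j}^{\prime\prime}\subset f_{j}L_{j}^{\prime}$.

We prove by induction on $j$ that for all $N$, every cycle
$x\in V_{j,\leq D_{0}}\otimes(L_{j}^{\prime\prime})_{\geq-N}$ is the boundary
of an element of
\begin{equation}
V_{j+1,\leq D_{j+1}}\otimes(L_{j})_{\geq-N-(D_{j+1}-D_{0})}.  \label{range}
\end{equation}
Set $N^{\prime}=N+D_{j+1}-D_{j}$ and choose
$y\in V_{j,\leq D_{0}}\otimes(L_{j}^{\prime})_{\geq-N^{\prime}}$ with
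$\lambda_{f_{j}}y=x$. If $j=0$, set $w=0$. If $j>0$, then
$\lambda_{f_{j}}\partial y=\partial x=0$, so $\partial y$ is a cycle in
$V_{j-1,\leq D_{0}}\otimes(L_{j-1}^{\prime\prime})_{\geq-N^{\prime}}$. By
induction, $\partial y=\partial w$ for some
\begin{equation*}
w\in V_{j,\leq D_{j}}\otimes(L_{j-1})_{\geq-N-(D_{j+1}-D_{0})}.
\end{equation*}
In both cases $y-w$ is a cycle in the domain of $h_{j}$, and
$\lambda_{f_{j}}w=0$. Hence
\begin{equation*}
x=\lambda_{f_{j}}(y-w)=\partial h_{j}(y-w),
\end{equation*}
and $h_{j}(y-w)$ lies in (\ref{range}).
\end{proof}

\begin{example}
Let $m=1$ and let $x$ be a $1$-cycle. Divide $x$ by $f_{1}$ to obtain $y_{1}$,
and then divide $\partial y_{1}$ by $f_{0}$ to obtain $y_{0}$. The proof gives
\begin{equation*}
x=\partial\left(h_{1}y_{1}-h_{1}h_{0}y_{0}\right).
\end{equation*}
The homotopy $h_{0}$ is never applied to a value of $h_{1}$. For this reason
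$|f_{1}|$ may be much larger than $D_{1}$.
\end{example}

\subsection{The fundamental inequality}

From now on, let $H$ be a Hopf algebra as in Section 2 with
$\Tor_{m}^{H}(\Bbbk,H^{\vee})\neq0$, and set $T=(m+1)^{2}$. Let $b_{n}(N)$ be
the number of words of length $\leq m$ and weight $\leq N$ in the letters
$(i,f)$ with $d_{i}>n/2$.

The device of letting a subquotient act on the homology of an ideal, and
comparing their growth, comes from \cite{FHT03} and \cite{FHT09}. Staircases
give it the following quantitative form, valid in every characteristic.

\begin{theorem}
\label{inequality}There is a number $n_{0}$ with the following property. Let
$n\geq n_{0}$ be real, suppose that $r=\lfloor\rho(n)/T\rfloor\geq1$, and let
$2\leq t_{0}<t_{1}<\cdots<t_{T}$ be integers. Then for some $a$ with
$0\leq a<T$,
\begin{equation}
\binom{r}{t_{a+1}-t_{a}}\leq b_{n}(t_{a}n)\,b_{n}(t_{a+1}n).  \label{fund}
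\end{equation}
\end{theorem}

\begin{proof}
Choose a non-zero $z\in\Tor_{m}^{H}(\Bbbk,H^{\vee})$ of internal degree $c$.
Since $\Tor$ commutes with direct limits, $z$ comes from
$\Tor_{m}^{H}(\Bbbk,(H^{\vee})_{\geq-e})$ for some $e\geq1$. Let
$n_{0}=\max(2e,|c|)$, and suppose that (\ref{fund}) fails for every $a$.

For $0\leq\ell\leq m+1$, set
\begin{equation*}
s_{\ell}=g(n/2)+\ell(m+1)r,\qquad N_{\ell}=t_{\ell(m+1)}n-c,\qquad
M_{\ell}=(O_{s_{\ell}})_{\geq-N_{\ell}}.
\end{equation*}
Then $n/2<d_{i}\leq n$ for $s_{0}<i\leq s_{m+1}$. Since $e\leq n/2$ and
$N_{0}\geq n$, we have a chain of $H$-submodules
\begin{equation*}
(H^{\vee})_{\geq-e}\subset M_{0}\subset M_{1}\subset\cdots\subset M_{m+1}\subset H^{\vee}.
\end{equation*}
Let $J=K_{s_{0}}$. We claim that for $j,\ell\leq m$, the map
\begin{equation}
\Tor_{j}^{J}(\Bbbk,M_{\ell})\rightarrow\Tor_{j}^{J}(\Bbbk,M_{\ell+1})  \label{ghost}
\end{equation}
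is zero in internal degrees $\leq c$.

Fix $\ell$. Let $K=K_{s_{\ell+1}}$, $E=J\mm K$ and
$M=O_{s_{\ell+1}}=(H\mm K)^{\vee}$. By Lemma \ref{series}, $E$ is commutative,
and its sub Hopf algebra $K_{s_{\ell}}\mm K$ has a primitive subspace $W$ of
dimension $(m+1)r$ in degrees $\leq n$. Write
$W=W_{0}\oplus\cdots\oplus W_{m}$ with each $W_{j}$ graded of dimension $r$,
and set $E_{j}=S(W_{j})\subset E$. The algebra $H\mm K$ is free over its sub
Hopf algebra $S(W)=E_{0}\otimes\cdots\otimes E_{m}$. Dualizing, we obtain a
decomposition of $M$ as in Theorem \ref{stair}. Furthermore,
$O_{s_{\ell}}\subset Y$ because $\bar{K}_{s_{\ell}}$ annihilates $O_{s_{\ell}}$.

Let $V\otimes J$ be the minimal resolution of the right $J$-module $\Bbbk$
and let $F=(V\otimes J)\otimes_{J}E$. Since $J$ is free over $K$,
\begin{equation*}
V_{i}=\Tor_{i}^{J}(\Bbbk,\Bbbk)\text{ \ \ and \ \ }
H_{i}(F)=\Tor_{i}^{J}(\Bbbk,J\otimes_{K}\Bbbk)=\Tor_{i}^{K}(\Bbbk,\Bbbk).
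\end{equation*}
Set $D_{j}=t_{\ell(m+1)+j}n$ for $0\leq j\leq m+1$. By Lemma \ref{words}, the
right-hand side in Proposition \ref{exists} is at most
$b_{n}(D_{j})b_{n}(D_{j+1})$. Write $D_{j+1}-D_{j}=kn$. The square-free
monomials of length $k$ in a basis of $W_{j}$ show that the left-hand side is
at least $\binom{r}{k}$. Since (\ref{fund}) fails, a staircase exists.

A class in $\Tor_{j}^{J}(\Bbbk,M_{\ell})$ of internal degree $\leq c$ is
represented by a cycle in $V_{j}\otimes M_{\ell}$. This cycle lies in
$V_{j,\leq D_{0}}\otimes Y_{\geq-N_{\ell}}$, because $c+N_{\ell}=D_{0}$. Since
$N_{\ell}+D_{m+1}-D_{0}=N_{\ell+1}$, Theorem \ref{stair} shows that it bounds
in $V\otimes M_{\ell+1}$. This proves the claim.

For any $H\mm J$-module $Z$, the bar construction computing
$\Tor^{H\mm J}(\Bbbk,Z)$ in internal degree $c$ involves only $Z_{\leq c}$. So
by the claim, each inclusion $M_{\ell}\subset M_{\ell+1}$ induces zero on the
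terms $E_{i,m-i}^{2}$ of (\ref{HS}) in internal degree $c$. It therefore
lowers the filtration on $\Tor_{m}^{H}(\Bbbk,-)$ in that degree. This
filtration has $m+1$ steps, so the composite $M_{0}\subset M_{m+1}$ induces
zero. Hence $z=0$, a contradiction.
\end{proof}

\section{The growth of loop space homology}

We now distinguish two cases, according to whether the function $\rho$ is
bounded. Let $H$, $m$ and $T$ be as in Theorem \ref{inequality}.

\subsection{Sparse primitives}

This half of the alternative is in substance due to F\'{e}lix, Halperin and
Thomas \cite{FHT91}, \cite{FHT93}. We include a proof of the form we need.

\begin{proposition}
\label{sparse}If $\rho$ is bounded, then $H$ is finitely generated and
$\Pi_{H}$ is a finite product of factors $(1-t^{d})^{-1}$ and
$1+t^{d}+\cdots+t^{(h-1)d}$.
\end{proposition}

\begin{proof}
Since $g(N)=O(\log N)$, the space $P$ vanishes on arbitrarily long intervals
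of arbitrarily high degrees. Let $G$ be the sub Hopf algebra generated by
$H_{\leq e}$, acting on itself by the adjoint action. By cocommutativity, the
reduced coproduct $\bar{\Delta}$ is $G$-linear.

We first show by induction on degree that $\ad(G)x$ is finite dimensional for
every homogeneous $x\in\bar{G}$. By induction, $\bar{\Delta}x$ generates a
finite dimensional submodule of $G\otimes G$. So $\ad(G)x$ consists of
primitives in all large degrees, and it vanishes in some $e$ consecutive
degrees above $|x|$. Since $G$ is generated in degrees $\leq e$, it vanishes
in all higher degrees as well.

Consequently, $U=\ad(G)(G_{\leq e})$ is a finite dimensional $\ad$-stable
subcoalgebra that generates $G$. If $G\neq\Bbbk$, then $U\cap P$ is non-zero
and $\ad$-stable. An element $v$ of top degree in $U\cap P$ is
$\ad$-invariant, hence central. It generates a central sub Hopf algebra $Z$,
equal to $\Bbbk\lbrack v]$ or $\Bbbk\lbrack v]/(v^{h})$, and the image of $U$
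in $G\mm Z$ has smaller dimension. By induction on $\dim U$, the Hopf algebra
$G$ is a finite iterated central extension of such algebras $Z$. So $\Pi_{G}$
has the stated form. Let $\mu(G)$ be the order of its pole at $t=1$, and let
$\delta(G)$ be its degree as a rational function.

If $Z=\Bbbk\lbrack v]$, then $v$ acts surjectively on $G^{\vee}$ with kernel
$(G\mm Z)^{\vee}$. If $Z=\Bbbk\lbrack v]/(v^{h})$, then $G^{\vee}$ is $Z$-free
and $v^{h-1}$ identifies $G^{\vee}/vG^{\vee}$ with $(G\mm Z)^{\vee}$. In both
cases $\Tor^{Z}(\Bbbk,G^{\vee})$ is the module $(G\mm Z)^{\vee}$ shifted by
the bidegree $(\mu(Z),-\delta(Z))$. By (\ref{HS}) and induction,
$\Tor^{G}(\Bbbk,G^{\vee})$ is concentrated in bidegree $(\mu(G),-\delta(G))$.

Now let $z\in\Tor_{m}^{H}(\Bbbk,H^{\vee})$ be non-zero of internal degree $c$.
For all large $e$, the class $z$ comes from $\Tor_{m}^{G}(\Bbbk,H^{\vee})$. By
freeness, the $G$-module $H^{\vee}$ is a sum of copies of $G^{\vee}$ shifted
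by non-positive degrees. Hence $\mu(G)=m$ and $\delta(G)\leq-c$. If
$G\subsetneq G^{\prime}$ are two such subalgebras, then
$\Pi_{G^{\prime}}/\Pi_{G}$ has non-negative integer coefficients and is
bounded as $t\rightarrow1^{-}$. It is therefore a non-constant polynomial, and
$\delta(G^{\prime})>\delta(G)$. So the chain of these subalgebras stabilizes,
and $H=G$ for large $e$.
\end{proof}

\subsection{Many primitives}

In the next two lemmas, ``$u$ is large'' means that $u$ exceeds a constant
depending only on $H$ and $m$. Note that if $u=\rho(n)$ is large, then
$n\geq n_{0}$ because $H$ has finite type. We write $r=\lfloor u/T\rfloor$ and
use the inequality $\binom{r}{k}\geq(r/k)^{k}$ for $1\leq k\leq r$. The first
lemma passes to a higher degree with almost no loss in the rate
$(\log\rho(n))/n$.

\begin{lemma}
\label{jump}Let $u=\rho(n)$ be large and set $\varepsilon=(\log u)^{-1/2}$.
Then there is a real number $n^{\prime}\leq n(\log u)^{T}$ such that
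\begin{equation*}
\rho(n^{\prime})\geq u^{2}\text{ \ \ and \ \ }
\frac{\log\rho(n^{\prime})}{n^{\prime}}\geq(1-\varepsilon)\frac{\log u}{n}.
\end{equation*}
\end{lemma}

\begin{proof}
Set $q=\lceil10/\varepsilon\rceil$, $t_{a}=(4m+2)q^{a}$ and $\tau=t_{T}$. Then
$\tau\leq(\log u)^{T}$ for large $u$. If no such $n^{\prime}$ exists, then
\begin{equation*}
\rho(x)\leq u^{2+(1-\varepsilon)x/n}\quad\text{for all }0<x\leq\tau n.
\end{equation*}

Let $1\leq l\leq\tau$ be an integer. The interval $(n/2,ln]$ is covered by at
most $2l$ intervals $(x/2,x]$ with $x\leq ln$. If $d_{i}>n/2$, there are at
most $2l$ letters $(i,f)$ of weight $\leq ln$. So the number of letters with
$d_{i}>n/2$ and weight $\leq ln$ is at most
\begin{equation*}
4\tau^{2}u^{2+(1-\varepsilon)l}\leq u^{3+(1-\varepsilon)l}.
\end{equation*}

Let $t\leq\tau$ be an integer, and consider a word counted by $b_{n}(tn)$.
Round the weights of its letters up to multiples $l_{1}n,\ldots,l_{j}n$ of
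$n$. Then $l_{i}\leq\tau$ and $\sum l_{i}\leq t+m$. There are at most
$(\tau+1)^{m}\leq u$ such sequences $(l_{i})$, so
\begin{equation*}
b_{n}(tn)\leq u\cdot u^{3m+(1-\varepsilon)(t+m)}\leq u^{t_{0}+(1-\varepsilon)t}.
\end{equation*}

Fix $a<T$ and let $k=t_{a+1}-t_{a}$. Then $k\geq9t_{a}/\varepsilon$, and hence
\begin{equation*}
b_{n}(t_{a}n)\,b_{n}(t_{a+1}n)\leq u^{4t_{a}+(1-\varepsilon)k}<u^{(1-\varepsilon/2)k}.
\end{equation*}
On the other hand, $u^{\varepsilon/2}=\exp(\frac{1}{2}\sqrt{\log u})\geq2T\tau$
for large $u$. So $r/k\geq u^{1-\varepsilon/2}$ and
$\binom{r}{k}\geq u^{(1-\varepsilon/2)k}$. Thus (\ref{fund}) fails for every
$a$, contrary to Theorem \ref{inequality}.
\end{proof}

The second lemma loses a constant factor in the rate, but covers all the
intermediate degrees.

\begin{lemma}
\label{fill}Set $\kappa=(T+1)(8m+2)$. If $u=\rho(n)$ is large, then
$g(\kappa ln)\geq u^{l}$ for every integer $l$ with $1\leq l\leq u^{1/4}$.
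\end{lemma}

\begin{proof}
Let $k=(8m+2)l$ and $t_{a}=(a+1)k$, so that $t_{T}=\kappa l$. Suppose that
$g(t_{T}n)<u^{l}$. Then the number of letters with $d_{i}>n/2$ and weight
$\leq t_{T}n$ is at most $2t_{T}u^{l}\leq u^{2l}-1$. So
$b_{n}(t_{T}n)\leq u^{2ml}$, and the right-hand side of (\ref{fund}) is at
most $u^{4ml}$ for every $a$. But $r/k\geq u^{1/2}$ for large $u$, so the
left-hand side is at least $u^{k/2}=u^{(4m+1)l}$. This contradicts Theorem
\ref{inequality}.
\end{proof}

\begin{theorem}
\label{dichotomy}Let $H$ be a connected cocommutative Hopf algebra of finite
type and finite depth over a field, with primitive subspace $P$. Then exactly
one of the following holds:

\begin{enumerate}
\item[\textit{(i)}] $H$ is finitely generated and $\dim H_{\leq N}$ is bounded
by a polynomial in $N$.

\item[\textit{(ii)}] There is a constant $B>1$ such that
$\dim P_{\leq N}\geq B^{N}$ for all large $N$.
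\end{enumerate}

\noindent In case (ii) we also have, in $(0,\infty]$,
\begin{equation}
\lim_{N\rightarrow\infty}\frac{\log\dim H_{\leq N}}{N}=
\limsup_{N\rightarrow\infty}\frac{\log\dim P_{\leq N}}{N}.  \label{rate}
\end{equation}
\end{theorem}

\begin{proof}
The two cases exclude each other. If $\rho$ is bounded, Proposition
\ref{sparse} gives (i). Suppose that $\rho$ is unbounded, and choose $n_{1}$
with $u_{1}=\rho(n_{1})$ large. Repeated application of Lemma \ref{jump} gives
numbers $n_{j}$ and $u_{j}=\rho(n_{j})$ with
\begin{equation*}
u_{j+1}\geq u_{j}^{2}\text{ \ \ and \ \ }n_{j+1}\leq n_{j}(\log u_{j})^{T}.
\end{equation*}
Since $H$ has finite type, $n_{j}\rightarrow\infty$. The losses
$\varepsilon_{j}=(\log u_{j})^{-1/2}$ satisfy
$\varepsilon_{j+1}\leq\varepsilon_{j}/\sqrt{2}$, so
$\sum\varepsilon_{j}<4\varepsilon_{1}<1$. Therefore, for all $j$,
\begin{equation}
\frac{\log u_{j}}{n_{j}}\geq\beta:=(1-4\varepsilon_{1})\frac{\log u_{1}}{n_{1}}>0.  \label{beta}
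\end{equation}

Given a large $N$, let $j$ be the greatest index with $\kappa n_{j}\leq N$,
and let $l=\lfloor N/(\kappa n_{j})\rfloor$. Since $N<\kappa n_{j+1}$, we have
$1\leq l\leq(\log u_{j})^{T}\leq u_{j}^{1/4}$. By Lemma \ref{fill},
\begin{equation*}
g(N)\geq u_{j}^{l}\geq\exp(\beta n_{j}l)\geq\exp\left(\beta N/(2\kappa)\right).
\end{equation*}
This proves (ii).

Let $\alpha$ be the right-hand side of (\ref{rate}). The series $\Pi_{H}(t)$
is dominated by $\prod(1-t^{d_{i}})^{-1}$, which converges for
$0<t<\exp(-\alpha)$. So the upper limit of $\frac{1}{N}\log\dim H_{\leq N}$ is
at most $\alpha$.

Conversely, $g(N)$ is a sum of $O(\log N)$ values $\rho(x)$ with $x\leq N$, so
$\alpha$ is also the upper limit of $(\log\rho(x))/x$. Hence we may choose
$n_{1}$ so that the number $\beta$ in (\ref{beta}) exceeds any given number
less than $\alpha$. Fix an integer $L\geq2$. Given a large $N$, let $j$ be the
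greatest index with $Ln_{j}\leq N$, and let $k=\lfloor N/n_{j}\rfloor$. Then
$k\leq L(\log u_{j})^{T}$ and $kn_{j}\geq(1-1/L)N$, and $j\rightarrow\infty$
with $N$. Counting square-free monomials in Borel generators of $H^{\vee}$
gives $\dim H_{\leq N}\geq\binom{u_{j}}{k}$, so
\begin{equation*}
\log\dim H_{\leq N}\geq k(\log u_{j}-\log k)\geq(1-o(1))(1-1/L)\beta N.
\end{equation*}
Since $L$ is arbitrary, (\ref{rate}) follows.
\end{proof}

\begin{remark}
We do not prove that the upper limit in (\ref{rate}) is a limit. That is
known for the rational loop space homology of finite complexes, in a
sharper form \cite{FHT09}.
\end{remark}

\subsection{Loop spaces}

Here is our main theorem. Its case $\Bbbk=\mathbb{F}_{p}$ with $X$ a finite
complex is the conjecture of \cite{FHT93}.

\begin{theorem}
\label{main}Let $\Bbbk$ be a field and let $X$ be a simply connected space
with each $H_{i}(X;\Bbbk)$ finite dimensional. Assume that
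$H^{\ast}(X;\Bbbk)$ is a finitely generated algebra, or that $X$ has finite
Lusternik-Schnirelmann category. Then $H=H_{\ast}(\Omega X;\Bbbk)$ satisfies
exactly one of the following:

\begin{enumerate}
\item[\textit{(i)}] $H$ is a finitely generated algebra and
$\sum_{i\leq N}\dim H_{i}$ is bounded by a polynomial in $N$.

\item[\textit{(ii)}] There is a constant $B>1$ such that the primitives of $H$
satisfy $\sum_{i\leq N}\dim P_{i}\geq B^{N}$ for all large $N$, and
(\ref{rate}) holds.
\end{enumerate}
\end{theorem}

\begin{proof}
The singular chains on the Moore loop space of $X$ form a DG bialgebra $A$,
whose homology $H$ is a connected cocommutative Hopf algebra of finite type.
There is a standard isomorphism of algebras
$\Ext_{A}(\Bbbk,\Bbbk)\approx H^{\ast}(X;\Bbbk)$ (see \cite{DGI}). So $H$ has
finite depth, by Proposition \ref{depth} under the first hypothesis and by the
depth theorem of \cite{FHLT} under the second. Now apply Theorem
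\ref{dichotomy}.
\end{proof}

We close with three consequences.\vspace{0.1in}

\noindent(1) Let $M$ be a closed simply connected manifold with a
$C^{\infty}$ Riemannian metric. By work of Gromov and Yomdin, the geodesic
flow has positive topological entropy if
$\sum_{i\leq N}\dim H_{i}(\Omega M;\Bbbk)$ grows exponentially for some field
$\Bbbk$ (see \cite[Ch. 5]{Paternain}). So if the entropy vanishes,
$H_{\ast}(\Omega M;\Bbbk)$ is finitely generated and of polynomial growth for
every field $\Bbbk$.\vspace{0.1in}

\noindent(2) Let $\Gamma$ be a finite group and let
$\Gamma^{\prime}=O^{p}(\Gamma)$. The completion $B\Gamma_{p}^{\wedge}$ has
finite fundamental group and universal cover
$(B\Gamma^{\prime})_{p}^{\wedge}$. The mod $p$ cohomology of this cover is
$H^{\ast}(\Gamma^{\prime};\mathbb{F}_{p})$, which is finitely generated
\cite{Evens}. Hence $H_{\ast}(\Omega(B\Gamma_{p}^{\wedge});\mathbb{F}_{p})$
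grows either polynomially or exponentially. This sharpens the alternative of
\cite{Levi}.\vspace{0.1in}

\noindent(3) Let $(H,\omega^{j,i})$ be a connected $A_{\infty}$-bialgebra of
finite type in the sense of \cite{SU}, with strict unit and counit,
$\omega^{1,1}=0$ and $\omega^{2,1}$ cocommutative. The lowest structure
relations say that $(H,\omega^{1,2},\omega^{2,1})$ is a Hopf algebra. Suppose
that the bar construction of $(H,\omega^{1,i})$ has finite dimensional
homology. Then Proposition \ref{depth}(i) applies to the cobar construction on
this bar construction, and $H$ satisfies the alternative of Theorem
\ref{dichotomy}.

\end{document}
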